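\documentclass[preprint,amsmath,amssymb]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\db}{\bar\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\emph{Proof. }}
\newcommand{\epf}{\hfill$\square$\medskip}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The optimal fermion mass gap in gauge and gravity backgrounds on $T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the lightest nonzero Dirac mass $m_1$ on a two-dimensional torus with an
arbitrary metric and a flat $U(1)$ gauge field, and determine the infimum of
$m_1^2\,{\rm Area}$ for every conformal class and every Wilson line. When zero modes
are present it is $\min(4\pi,4\pi^2/y)$, where $y$ is the imaginary part of the reduced
modulus. This proves a conjecture of Karpukhin, M\'etras and Polterovich. When they are
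absent it is $4\pi$ times the fraction of the dual torus that a Hele-Shaw flow, injected
at the origin, has filled when it reaches the Wilson line. Lower bounds for all gauge
fields of zero total flux follow.
\end{abstract}

\maketitle

\section{Introduction}

In a compactification on $M^4\times T^2$, the four-dimensional fermion masses are the
eigenvalues of the Dirac operator on the torus. Duan, Liu and Wang \cite{DLW} considered
a torus of revolution with a $U(1)$ field and wrote down normalizable solutions of the
massless equation. They assumed that the other levels are too heavy to be excited. For a
flat gauge field their solutions are single-valued only if the Wilson lines are trivial.
Two questions therefore arise. How light can the fermion be when the Wilson lines are not
trivial? How small can the gap above the zero modes be when they are?

Both ask for the infimum of $m_1^2\,{\rm Area}$ over a conformal class of metrics, where
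$m_1$ is the smallest nonzero mass. For a spin structure without gauge field, this is the
square of the B\"ar--Hijazi--Lott invariant. It equals $4\pi$ on the sphere \cite{Bar}.
On any closed surface it is positive and at most $4\pi$, and it is attained if it is less
than $4\pi$ \cite{Lott,Ammann}. Martynyuk \cite{Mart} recently extended the existence
theorem to higher eigenvalues. On tori with nontrivial spin structure, Ammann and Humbert
\cite{AH} found the limits of the invariant at the ends of the moduli space.

The closest work is that of Karpukhin, M\'etras and Polterovich \cite{KMP}. Using an
energy gap for harmonic tori \cite{FLPP}, they showed that the flat metric is optimal on
sufficiently long tori. For the trivial spin structure their condition is $y>2\pi$, and
they conjectured the value $\min(4\pi,4\pi^2/y)$ for all $y$. We prove this conjecture.
We also find the infimum for all other Wilson lines, including the three nontrivial spin
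structures, in every conformal class.

Several of our tools come from earlier work. Extremal metrics are related to constant
mean curvature surfaces and harmonic maps \cite{Ammann,KMP}, whose spectral curves were
introduced in Refs.~\cite{PS,Hitchin}. Schmidt \cite{Schmidt} proposed minimizing the
$L^2$ norm of a Dirac potential through its spectral curve, and deformations of such
curves with fixed conformal type are studied in Ref.~\cite{HOS}. The relation of Hele-Shaw
flow to Schwarz functions and integrable systems is found in Refs.~\cite{Rich,KMWZ}. Our
construction of metrics adapts the method of Segal and Wilson \cite{SW}. The new steps are
to project half of the spectral curve to the torus of Wilson lines, to compare its image
with an obstacle problem, and to apply the isoperimetric inequality to its boundary.

Section II sets up the Dirac equation, states the theorem and describes the extremal
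backgrounds. Section III proves the theorem in its two cases and applies it to the torus
of Ref.~\cite{DLW}. Section IV is a short conclusion.

\section{Dirac equation and extremal backgrounds}

\subsection{Masses and Wilson lines}

Every smooth metric on $T^2$ can be written as $\rho^2|dz|^2$ on $\mathbb C/\Lambda$,
where the lattice $\Lambda$ has covolume $\pi$. Let $d$ be the length of a shortest
nonzero vector of $\Lambda$, so that $y=\pi/d^2$. We write $\av f$ for the flat average
of $f$. Norms and the inner product $(\cdot,\cdot)$ on the torus refer to this average.

A flat gauge field and a spin structure together amount to a boundary condition
\begin{equation}\label{bc}
\psi(z+\ell)=e^{k\bar\ell-\bar k\ell}\,\psi(z),\qquad \ell\in\Lambda .
\end{equation}
We call $k$ the Wilson line. It lies in the dual torus $E$, which in our normalization
is again $\mathbb C/\Lambda$. The four spin structures are the half periods of $E$. Write
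the spinor as $\rho^{-1/2}\psi$ with $\psi=(u,v)$. By conformal covariance, the equation
for mass $m$ is
\begin{equation}\label{dirac}
D\psi=U\psi,\qquad D(u,v)=(-\partial v,\db u),\qquad U=\tfrac12 m\rho ,
\end{equation}
and $m^2\,{\rm Area}=4\pi\av{U^2}$. As is well known, zero modes exist exactly when
$k=0$, and they are the constant $\psi$. Our aim is to compute
\begin{equation}
\mu(k)=\frac1{4\pi}\inf_\rho\, m_1^2\,{\rm Area}.
\end{equation}
The flat metric gives the value ${\rm dist}(k,\Lambda)^2$ for $k\ne0$ and $d^2$ for $k=0$.

For $0<t<1$, let $w_t$ be the least nonnegative supersolution of
$\partial\db w\le1-\pi t\delta_0$ on $E$. By the standard theory of the obstacle problem
(see Ref.~\cite{GR}), $w_t$ is locally $C^{1,1}$ away from $0$ and
\begin{equation}\label{HS}
\partial\db w_t=\chi_{K_t}-\pi t\,\delta_0,\qquad K_t=\{w_t>0\}.
\end{equation}
The set $K_t$ is the Hele-Shaw domain with source at $0$. It is open, connected,
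symmetric under $k\to-k$, and has area $\pi t$. Define the arrival time
\begin{equation}
\tau(k)=\inf\{t:\ k\in K_t\},
\end{equation}
with $\tau(k)=1$ if there is no such $t$. Let $G$ be the Green function of $E$, with
$\partial\db G=1-\pi\delta_0$ and $\min G=0$.

\begin{theorem}\label{main}
The following holds in every conformal class.

{\rm(I)} If $k\ne0$, then $\mu(k)=\tau(k)$. This equals $1$ exactly at the global minima
of $G$. For all other $k\neq0$ the infimum is attained by a smooth metric.

{\rm(II)} $\mu(0)=\min(1,\pi/y)$. For $y>\pi$ the flat metrics are the only minimizers.
\end{theorem}

We first record what is needed about $K_t$. A variable point of $E$ is denoted by $\kappa$.

\begin{lemma}\label{obst}
{\rm(a)} Let $s\le t<1$. Suppose that $w\ge0$ is continuous on $E\setminus\{0\}$, that
$w+s\log|\kappa|^2$ is continuous at $0$, and that
$\partial\db w\ge\chi_{\{w>0\}}-\pi s\delta_0$. Then $w\le w_t$.

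{\rm(b)} $\overline{K_s}\subset K_t$ for $s<t$. The function $\tau$ is continuous and its
level sets have area zero.

{\rm(c)} $\tau(k)=1$ if and only if $G(k)=0$.
\end{lemma}

\pf (a) The difference $w-w_t$ is subharmonic where it is positive. If it had a positive
maximum it would be constant. Then $w>0$ everywhere, and integration gives the false
inequality $0\ge\pi-\pi s$.

(b) By (a), $w_t-w_s\ge0$. This function tends to $+\infty$ at $0$, so it is positive on
a small circle about $0$. For all small $e\in\mathbb C$ we thus have
$w_s(\cdot-e)\le w_t$ on the circle. The maximum principle extends this to the outside of
the circle, so $\overline{K_s}\subset K_t$. It follows that
$\{\tau<t\}=\bigcup_{s<t}K_s$ is open and $\{\tau\le t\}=\bigcap_{s>t}\overline{K_s}$ is
closed. Both have area $\pi t$.

(c) The function $tG$ is a supersolution, so $w_t\le tG$ and $w_t$ vanishes at the minima
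of $G$. Since $\partial\db(G-w_t)=\chi_{E\setminus K_t}-\pi(1-t)\delta_0$, we also get
$w_t\to G$ on $E\setminus\{0\}$ as $t\to1$. \epf

\subsection{Extremal metrics}

For spin structures the next lemma is essentially due to Ammann \cite{Ammann}. We include
a proof that covers all Wilson lines.

\begin{lemma}\label{exist}
We have $\mu\le1$. The function $\mu$ is continuous on $E\setminus\{0\}$, and $\mu(0)$ is
continuous in $\Lambda$. If $t=\mu(k)<1$, then Eqs.~(\ref{bc}) and (\ref{dirac}) have a
smooth solution with
\begin{equation}\label{EL}
U=|u|^2+|v|^2>0,\qquad \av{U^2}=t .
\end{equation}
Every minimizing metric arises from such a solution, and
$q=\bar v\,\partial u-u\,\partial\bar v$ is a nonzero constant.
\end{lemma}

\pf Let $\Phi$ range over spinors orthogonal to $\ker D$. Then
$2/m_1=\sup(\Phi,D^{-1}\Phi)/\av{\rho^{-1}|\Phi|^2}$. H\"older's inequality gives
$\|\Phi\|_{4/3}^2\le\|\rho\|_2\av{\rho^{-1}|\Phi|^2}$, with equality only for
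$\rho\propto|\Phi|^{2/3}$. Hence, as in Ref.~\cite{Lott},
\begin{equation}\label{J}
\mu^{-1/2}=J:=\sup\{(\Phi,D^{-1}\Phi):\ \|\Phi\|_{4/3}=1\},
\end{equation}
and a minimizing metric has $\rho\propto|\Phi|^{2/3}$ for a maximizer $\Phi$. The
continuity statements follow from the norm continuity of
$D^{-1}:L^{4/3}\to W^{1,4/3}\subset L^4$ in the parameters.

B\"ar's sharp inequality $m^2{\rm Area}\ge4\pi$ on the sphere \cite{Bar} says that the
supremum (\ref{J}) on the plane, with measure $d^2z/\pi$, equals $1$. Near the diagonal,
the kernel of $D^{-1}$ differs from the planar kernel by a bounded function.
Concentrating planar test spinors, with their mean removed if $k=0$, gives $J\ge1$.

Next let $r_n\rightharpoonup0$ in $L^{4/3}$, and choose smooth $\chi_j$ of small support
with $\sum\chi_j^2=1$. Operators with bounded kernels, such as $[\chi_j,D^{-1}]$, are
compact from $L^{4/3}$ to $L^4$. Therefore
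\[
(r_n,D^{-1}r_n)\le\sum_j\|\chi_jr_n\|_{4/3}^2+o(1)\le\|r_n\|_{4/3}^2+o(1).
\]
The last step is the reverse Minkowski inequality in $L^{2/3}$.

Suppose $J>1$. By Ekeland's principle there is a maximizing sequence with
$D^{-1}\Phi_n-J|\Phi_n|^{-2/3}\Phi_n\to0$ in $L^4$ modulo $\ker D$. By Rellich's theorem
a subsequence converges weakly and almost everywhere to some $\Phi$. Put
$\vartheta=\|\Phi\|_{4/3}^{4/3}$. The Brezis--Lieb lemma and the last estimate give
$J\le J\vartheta^{3/2}+(1-\vartheta)^{3/2}$, which forces $\vartheta=1$. So $\Phi$ is a
maximizer, and $\psi=J^{-1/2}|\Phi|^{-2/3}\Phi$ solves $D\psi=U\psi$ with $U=|\psi|^2$
and $\av{U^2}=J^{-2}$. Split $U$ into a bounded part and a part of small $L^2$ norm. A
Neumann series then gives $\psi\in L^r$ for all finite $r$, and elliptic regularity gives
smoothness.

The Dirac equation implies $\partial U=\bar u\,\partial u+v\,\partial\bar v$. From this,
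$\db q=-U\partial U+U\partial U=0$. Since $q$ is periodic, it is constant. Where $U>0$,
solving these two relations for $\partial u$ and $\partial\bar v$ gives the case
$\lambda=1$ of the system
\begin{equation}\label{lax}
\db u=Uv,\qquad \partial v=-Uu,\qquad
\partial\frac uU=\frac{q\,v}{\lambda U^2},\qquad
\db\frac vU=-\frac{\lambda\bar q\,u}{U^2}.
\end{equation}
For every $\lambda\in\mathbb C^*$ its compatibility condition is the sinh-Gordon equation
\begin{equation}\label{sG}
\partial\db\log U=|q|^2U^{-2}-U^2 .
\end{equation}

The column $Z=(u,\bar v)^T$ satisfies $\db Z=MZ$ with the smooth matrix
$M=(v,-\bar u)^TZ^\dagger$. It is thus a holomorphic section of a rank two bundle, and its
zeros are isolated, of finite orders $n_j$. If $q=0$, integration of (\ref{sG}) gives
$t=\sum n_j$, which contradicts $0<t<1$. So $q\neq0$, and then $\psi$ has no zeros. \epf

\subsection{The spectral curve}

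Fix a solution as in Lemma \ref{exist}. The system (\ref{lax}) is a flat connection that
depends holomorphically on $\lambda$. The Wronskian of two solutions is a constant
multiple of $U$, so the holonomy lies in $SL(2,\mathbb C)$. For $|\lambda|=1$ the quantity
$(|u|^2+|v|^2)/U$ is constant, so the holonomy is unitary. We write characters of
$\Lambda$ as
\[
\ell\mapsto e^{a\ell+b\bar\ell},\qquad
(a,b)\sim(a-\bar\gamma,b+\gamma)\ \ (\gamma\in\Lambda),\qquad x=b+\bar a .
\]
Thus $b\in E$ and $x\in\mathbb C$ are well defined. The character is unitary exactly when
$x=0$, and then $b$ is its Wilson line.

Consider first small $\lambda$, and put $v=U\eta$. The $\db$ equations for the periodic
factors of a Bloch solution are
\[
(\db+b)u=U^2\eta,\qquad(\db+b)\eta=-\lambda\bar qU^{-2}u .
\]
For small $b$ and $\lambda$, the mean-zero parts of $u,\eta$ are determined
holomorphically by the means $u_0,\eta_0$. Equation (\ref{sG}) gives
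$|q|^2\av{U^{-2}}=t$, so the averaged equations are
\[
(b+O(\lambda))u_0=(t+O(\lambda))\eta_0,\qquad
(b+O(\lambda))\eta_0=-(\lambda t/q+O(\lambda^2))u_0 .
\]
Put $\lambda=\zeta^2$. The determinant vanishes at a holomorphic $b(\zeta)$ with
$b^2=-\zeta^2t^2/q+O(\zeta^3)$. The kernel is one-dimensional, with $u_0=1$ and
$\eta_0=b/t+O(\zeta^2)$. By flatness, the $\partial$ part of the connection acts on this
kernel as a scalar $-a$. Averaging the equation for $\partial u$ gives
$a=\av{u\,\partial\log U}+q\eta_0/\lambda$. The two eigencharacters belong to $\pm\zeta$
and are mutually inverse. Hence $a$ and $b$ are odd in $\zeta$, and
\begin{equation}\label{pole}
a=-t/b+O(b).
\end{equation}
The map $(u,v)\mapsto(\bar v,-\bar u)$ sends $\lambda$ to $1/\bar\lambda$ and $(a,b)$ to
$(\bar b,\bar a)$. It gives the behaviour at $\lambda=\infty$.

Let $\hat\Sigma$ be the Riemann surface over $\mathbb C^*$ of $\sqrt{{\rm tr}^2-4}$,
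where the trace is that of the holonomy along a fixed $\ell\ne0$. It is connected, because
its two sheets are exchanged around $\lambda=0$. The eigenline of this holonomy is
holomorphic on $\hat\Sigma$, and it is a common eigenline of all the holonomies. So the
character $(a,b)$ is holomorphic on $\hat\Sigma$, and the sheet involution $\sigma$ changes
its sign.

On $|\lambda|=1$ we have ${\rm tr}^2-4\le0$. The zeros there have even order and are not
branch points. Let $\Sigma$ be the part of $\hat\Sigma$ over $0<|\lambda|\le1$, together
with the point $O=\{\zeta=0\}$. It is a compact bordered Riemann surface, and
$b:\Sigma\to E$ is holomorphic with $b(O)=0$.

Let ${\cal F}\subset E$ be the set of Wilson lines for which $D\psi=U\psi$ has a nonzero
solution.

\begin{lemma}\label{curve}
{\rm(a)} $k=b(P_0)$ for some $P_0\in\partial\Sigma$. The set $\cal F$ contains
$b(\partial\Sigma)$, and it contains $b(P)$ for every fixed point $P\ne O$ of $\sigma$.

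{\rm(b)} There is a smooth real function $h$ on $\Sigma\setminus\{O\}$ such that
$h-|b|^2$ is locally harmonic, $h+t\log|b|^2$ is smooth at $O$, and $h=dh=0$ on
$\partial\Sigma$. The area of $b(\Sigma)$, counted with multiplicity, is $\pi t$.

{\rm(c)} Along $\lambda=e^{i\theta}$ we have $|db/d\theta|\le\av U/2$.

{\rm(d)} The set ${\cal F}\setminus b(\partial\Sigma)$ is finite.
\end{lemma}

\pf (a) Take $P_0$ over $\lambda=1$. The function $x$ vanishes on $\partial\Sigma$ by
unitarity. It vanishes at the fixed points because it is odd.

(b) The real form $\bar x\,db+x\,d\bar b=d|b|^2+2\Re(a\,db)$ is closed and
$\sigma$-invariant. By (\ref{pole}) it has no period around $O$. The quotient of
$\Sigma\setminus\{O\}$ by $\sigma$ is a punctured disc, so the form equals $dh$ for an
invariant function $h$. Now $dh=0$ over the unit circle, which is connected, so we can
take $h=0$ there. Green's formula gives the area.

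(c) Put $f=\frac12\log U$ and $\phi=U^{-1/2}(\lambda u,v)^T$. For $|\lambda|=1$ the system
(\ref{lax}) becomes
\[
\db\phi=Q\phi,\qquad\partial\phi=-Q^\dagger\phi,\qquad
Q=\begin{pmatrix}-\db f&\lambda U\\-\bar q/U&\db f\end{pmatrix}.
\]
Let $\phi_0$ be the periodic factor of the Bloch solution, normalized by $|\phi_0|=1$. It
is annihilated by $\db+b-Q$ and by the adjoint of this operator. Differentiate in
$\theta$ and pair with $\phi_0$. This gives
$db/d\theta=i\lambda\av{U\bar\phi_{0,1}\phi_{0,2}}$, and (c) follows.

(d) For any solution of $D\psi=U\psi$, put
\[
\tilde v=\frac{U^2}q\,\partial\frac uU,\qquad \tilde u=-\frac{\partial\tilde v}U .
\]
Equation (\ref{sG}) gives $\db(\tilde v/U)=-\bar qu/U^2$. It then gives
$\partial\db\tilde v=\partial\tilde v\,\db\log U-U^2\tilde v$, that is,
$\db\tilde u=U\tilde v$. So $\psi\mapsto(\tilde u,\tilde v)$ is an injective linear map of
the finite-dimensional space of solutions with a given Wilson line $\kappa\in\cal F$. An
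eigenvector with eigenvalue $1/\lambda$ solves (\ref{lax}). If $|\lambda|=1$, then
$\kappa\in b(\partial\Sigma)$. Otherwise the same unitary character occurs over the two
distinct points $\lambda$ and $1/\bar\lambda$.

The map $(a,b):\hat\Sigma\to{\rm Hom}(\Lambda,\mathbb C^*)$ is proper, since
$|x|\to\infty$ at both ends. It has degree one onto its image. To see this, take $P$ near
$O$ with ${\rm dist}(\bar a(P),\Lambda)>d/4$. A point with the same character lies near
one of the ends. It cannot lie near $\lambda=\infty$, where $\bar a$ approaches $\Lambda$,
and near $O$ the map $b$ is injective. Consequently, characters with two preimages are
singular points of the image curve. These are isolated, so only finitely many of them are
unitary. \epf

\section{Lightest fermionic modes on $T^2$}

\subsection{Case I: $k\ne0$}

We begin with the lower bound $\mu(k)\ge\tau(k)$, for which we may assume $t=\mu(k)<1$.
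With $h$ as in Lemma \ref{curve}, define
\begin{equation}
w(\kappa)=\sum_{P\in\Sigma,\ b(P)=\kappa}\max(h(P),0),
\end{equation}
where preimages are counted with multiplicity. The extension of $h$ by zero across
$\partial\Sigma$ is $C^{1,1}$ there. Kato's inequality, pushed forward by $b$, gives
\[
\partial\db w\ \ge\ \#\{P:\ b(P)=\kappa,\ h(P)>0\}-\pi t\delta_0\ \ge\
\chi_{\{w>0\}}-\pi t\delta_0 .
\]
Lemma \ref{obst}(a) now gives $w\le w_t$.

At a boundary point where $db\ne0$, use $b$ as a coordinate. There $\Delta h=4$ and
$h=dh=0$ on the boundary, so $h>0$ just inside $\Sigma$. Such points are dense in
$\partial\Sigma$, and hence $b(\partial\Sigma)\subset\overline{K_t}$. In particular
$k\in\overline{K_t}$, and Lemma \ref{obst}(b) gives $\tau(k)\le t$.

For the upper bound, fix $0<t<1$. We construct a potential $U>0$ with $\av{U^2}=t$ for
which (\ref{dirac}) is solvable along the boundary of $\overline{K_t}$.

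By (\ref{HS}), the function $a=\partial w_t-\bar\kappa$ is holomorphic on the lift of
$K_t\setminus\{0\}$ to $\mathbb C$, and it satisfies
\begin{equation}\label{schwarz}
a(\kappa+\gamma)=a(\kappa)-\bar\gamma,\qquad
a=-\frac t\kappa+a_1\kappa+O(\kappa^3),\qquad
a=-\bar\kappa\ \text{ on }\partial K_t .
\end{equation}
So $-a$ is a Schwarz function, and Sakai's theorem \cite{Sakai} applies. It says that a
non-isolated boundary point is a regular point of an analytic arc, a point where two such
arcs touch, a holomorphically parametrized cusp, or a point near which the domain omits
only a subset of an analytic arc. The function $a$ extends across points of the last kind
and across isolated boundary points.

It follows that the interior of $\overline{K_t}$ is the interior of a compact bordered
Riemann surface $X$. The inclusion extends to a holomorphic map $b:X\to E$, which takes
$\partial X$ onto the boundary of $\overline{K_t}$. Let $O\in X$ be the point $b=0$, and
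let $\sigma$ be the involution $b\to-b$.

The differential $db$ vanishes only at the cusps. Divide it by a $\sigma$-invariant
holomorphic function with the same zeros and with value $1$ at $O$. This gives a
differential $\omega$ without zeros. Choose also a holomorphic function $g=b+O(b^2)$ whose
only zero on $X$ is $O$. Both functions exist by Weierstrass' theorem on open Riemann
surfaces. Let $H^2$ be the Hardy space in $L^2(\partial X,|\omega|)$, and set
\[
W_n(z)=e^{-tz/g}g^nH^2,\qquad z\in\mathbb C,\quad n\in\mathbb Z .
\]
Its elements are the functions $F$ that are holomorphic away from $O$, are of Hardy class
at the boundary, and satisfy $Fe^{tz/b}=O(b^n)$ at $O$. In this construction, norms and
inner products are those of $L^2(\partial X,|\omega|)$, linear in the first entry, and
$\partial,\db$ act on $z$.

There are unique vectors $F(z)\in W_{-1}\ominus W_0$ and $V(z)\in W_0\ominus W_1$ with
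\[
Fe^{tz/b}=b^{-1}+f_0(z)+O(b),\qquad Ve^{tz/b}=1+O(b).
\]
They depend smoothly on $z$. Differentiating the expansions shows that
\[
\db F-(\db f_0)V\in W_1,\qquad \db V\in W_1,\qquad \partial V+tF\in W_0 .
\]
Let $Y=e^{-tz/g}gY_0$ with a fixed $Y_0\in H^2$. Then $\db Y=0$ and $\partial Y\in W_0$.
Differentiating $(F,Y)=(V,Y)=0$ shows that $\db F$ and $\partial V$ are orthogonal to
$W_1$. Differentiating $\|V\|^2$ and $(F,V)=0$ then gives
\begin{equation}\label{toda}
\db F=(\db f_0)V,\qquad
\partial\frac V{\|V\|^2}=-\frac{tF}{\|V\|^2},\qquad
\db f_0=\frac{t\|F\|^2}{\|V\|^2}.
\end{equation}

By Cauchy's theorem and its converse \cite{Royden}, $H^2$ is its own annihilator under the
pairing $\oint F_1F_2\,\omega$. Hence the annihilator of $W_n(z)$ is $W_{-n}(-z)$. The
antiunitary involution $F_1\mapsto\bar F_1\bar\omega/|\omega|$ therefore takes $F(-z)$ to
a multiple of $V(z)$. By the residue theorem,
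\[
\|F(-z)\|\,\|V(z)\|=\Big|\oint F(-z)V(z)\,\omega\Big|=2\pi .
\]
The symmetry $\sigma$ gives $\|F(-z)\|=\|F(z)\|$. Now put
\begin{equation}\label{szego}
U=\frac{t\|F\|^2}{2\pi}=\frac{2\pi t}{\|V\|^2},\qquad u=F,\qquad
v=\frac{2\pi V}{\|V\|^2}.
\end{equation}
Then (\ref{toda}) becomes $\db u=Uv$, $\partial v=-Uu$ and $\db f_0=U^2/t$.

For $\ell\in\Lambda$, Eq.~(\ref{schwarz}) shows that $e^{a\ell+b\bar\ell}$ is
single-valued on $X\setminus\{O\}$ and has modulus one on $\partial X$. Multiplication by
it maps $W_n(z)$ unitarily onto $W_n(z+\ell)$, and it preserves the leading coefficients.
So it takes $F(z)$ and $V(z)$ to $F(z+\ell)$ and $V(z+\ell)$. It follows that $U$ is
periodic and that
\[
f_0(z+\ell)=f_0(z)+a_1\ell+\bar\ell .
\]
Thus $\av{\db f_0}=1$, which means $\av{U^2}=t$.

A nonzero Hardy function vanishes only on a null subset of $\partial X$. Evaluation of
$(u,v)$ at almost every $P\in\partial X$ therefore gives a nonzero solution of
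(\ref{dirac}) with Wilson line $b(P)$. By continuity, $\mu\le t$ on the whole boundary of
$\overline{K_t}$. On this boundary $\tau=t$.

Finally, let $\tau(k)<1$. By Lemma \ref{obst}(b), $\tau$ is not constant on any small disc
about $k$. Such a disc thus meets the boundary of some $\overline{K_t}$, where
$\mu\le\tau$. Continuity gives $\mu(k)\le\tau(k)$. If $\tau(k)=1$, we use $\mu\le1$
instead. Together with Lemmas \ref{obst}(c) and \ref{exist}, this proves part (I).

The answer is elementary in two situations. For $t\le d^2/4$, the domain $K_t$ is the disc
$|\kappa|^2<t$, on which $w_t=|\kappa|^2-t-t\log(|\kappa|^2/t)$. Hence
\begin{equation}\label{disc}
\mu(k)=|k|^2\qquad\text{for }0<|k|\le d/2 ,
\end{equation}
and the flat metric is optimal. In every conformal class this covers the spin structure
given by half of a shortest lattice vector. Secondly, on a rectangular torus the heat
kernel is a product of two factors, each smallest at the antipode. So $G$ is smallest at
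the doubly antiperiodic spin structure, and the infimum there is the spherical value
$4\pi$.

\subsection{Case II: $k=0$}

Suppose first that $y\ge\pi$. Rotate the lattice so that
$\Lambda=d\,\mathbb Z+(s_0+iH)\mathbb Z$ with $s_0$ real. Then $d\le1$ and
$H=yd=\pi/d\ge\pi$. Assume $t=\mu(0)<1$, and take any solution as in Lemma \ref{exist}.
The flat metric shows that $t\le d^2$. We will prove that $U$ is constant.

Follow $b$ from $P_0$ while $\lambda$ goes once around the unit circle, and lift this path
to a curve $c$ in $\mathbb C$ that starts at $0$. The path ends at $P_0$ or $\sigma P_0$,
so $c$ ends at a point $\gamma\in\Lambda$. The image of $\partial\Sigma$ consists of $c$
and its mirror image under $\kappa\to-\kappa$. By Lemma \ref{curve}(c), the length of $c$
satisfies
\begin{equation}\label{length}
L\le\pi\av U\le\pi\sqrt t,\qquad\text{so}\qquad L\le\pi d,\quad L<H .
\end{equation}
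Therefore $\gamma$ is real and $c$ stays in the strip $|\Im\kappa|<H/2$.

Let $n(\kappa)$ be the number of preimages of $\kappa$ in $\Sigma$, counted with
multiplicity. It has a constant value $n_0$ near the circle $\Im\kappa=H/2$. Lemma
\ref{curve}(b) and Stokes' theorem give
\[
\pi t=\pi n_0-2\int_c\Im\kappa\;d\Re\kappa .
\]
Close $c$ by its reflection in the real axis. The isoperimetric inequality for the signed
area of the resulting curve bounds the modulus of the integral by $L^2/2\pi$. Hence
\begin{equation}\label{dido}
|t-n_0|\le\av U^2\le\av{U^2}=t .
\end{equation}
Since $t<1$, we have $n_0\le1$. If $n_0=0$, equality holds throughout (\ref{dido}) and $U$
is constant. We exclude $n_0=1$ in three steps.

\emph{Step 1: $\gamma\ne0$.} Suppose $\gamma=0$, so that $c$ is closed. Away from
$b(\partial\Sigma)$ we then have
\[
n(\kappa)=1+\sum_{\ell\in\Lambda}\big[{\rm wind}(c,\kappa+\ell)
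+{\rm wind}(c,-\kappa+\ell)\big],
\]
and this number is odd at a half period. So each nonzero half period either lies on
$b(\partial\Sigma)$ or has a preimage fixed by $\sigma$. By Lemma \ref{curve}(a), all four
half periods belong to $\cal F$.

We now argue as in Ref.~\cite{FLPP}. The periodic solutions of (\ref{dirac}) on
$\mathbb C/2\Lambda$ form a quaternionic vector space. It has dimension at least four,
because the four real characters are distinct. Vanishing at a point is one quaternionic
condition. So there is a two-dimensional subspace $S$ whose elements all vanish at two
chosen points. For a bundle of degree zero on a torus, the quaternionic Pl\"ucker formula
\cite{FLPP} gives
\[
4\int U^2\,d^2z\ \ge\ 4\pi\sum_z\big[\nu_0(z)+\nu_1(z)-1\big],
\]
where $\nu_0(z)<\nu_1(z)$ are the vanishing orders of elements of $S$ at $z$. The left
side is $16\pi t$. Each chosen point contributes at least $2$ to the sum. Hence $t\ge1$,
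a contradiction.

So $|\gamma|\ge d$. The curve $c$ lies in the ellipse with foci $0,\gamma$ and major axis
$L\le\pi d$, and thus
\[
|\Im c|\le\tfrac d2\sqrt{\pi^2-1}<1.49\,d .
\]
Put $\xi=(\Im\kappa-H/2)/d$. Since $H/2>1.57\,d$, the band $B=\{|\xi|<1/20\}\subset E$
does not meet $b(\partial\Sigma)$.

\emph{Step 2: the minima of $G$ lie in $B$.} Summing over the rows of the lattice gives,
for $|\xi|\le y/2$,
\[
G=C+\frac{2\pi}y\xi^2-\sum_{j\in\mathbb Z}\log|1-e_j|^2,\qquad
e_j=e^{\pm2\pi i(\kappa-j(s_0+iH))/d},
\]
with the plus sign for $j\le0$ and the minus sign for $j\ge1$. The mean of $G$ on $\xi=0$
is $C$. Also $\log|1-e_j|^2\le2|e_j|$ and $\sum|e_j|=\cosh(2\pi\xi)/\sinh(\pi y)$. At a
global minimum we must therefore have
\[
\frac{\pi\xi^2}{y\cosh2\pi\xi}\le\frac1{\sinh\pi y}.
\]
This fails at $|\xi|=1/20$, because $400\cosh(\pi/10)/\pi<134$ and $134\,y<\sinh\pi y$ for
$y\ge\pi$. It fails at $|\xi|=y/2$, because $\pi y/4>2>\coth\pi y$. The left side is
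log-concave in $|\xi|$, so it also fails in between.

\emph{Step 3: comparison with Case I.} On $B$ consider the operator norm
\[
N(\kappa)=\|U^{1/2}(\db+\kappa)^{-1}U^{1/2}\| .
\]
This is $1/m_1$ for $\rho=2U$ and Wilson line $\kappa$. It is continuous and subharmonic,
being the norm of a holomorphic family of operators. It can equal $1$ only on
${\cal F}\cap B$, which is finite by Step 1 and Lemma \ref{curve}(d). So $N-1$ has a fixed
sign on the connected set $B\setminus\cal F$.

The half period $(s_0+iH)/2\in B$ has exactly one preimage, since $n_0=1$. That preimage is
fixed by $\sigma$, so the half period lies in $\cal F$ and $N\ge1$ there. By the mean value
inequality the sign cannot be negative. Hence $N\ge1$ on $B$, and so $\mu\le t<1$ on $B$.
But $B$ contains a minimum of $G$, where $\mu=1$ by part (I). This contradiction excludes
$n_0=1$.

We have shown that $U$ is constant. It is then a nonzero eigenvalue of the flat operator,
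so $t\ge d^2$. For $y>\pi$ we have $\mu(0)\le d^2<1$, so the argument applies. It gives
$\mu(0)=d^2=\pi/y$ and shows that every minimizer is flat. For $y=\pi$ it shows that
$\mu(0)<1$ is impossible, so $\mu(0)=1$.

It remains to treat $y<\pi$. The conformal classes with $y\le\pi$ form a compact set. If
$\mu(0)<1$ somewhere on it, then $\mu(0)$ has a local minimum below $1$ at a lattice with
$y<\pi$. The supremum $J$ has a local maximum there. An area-preserving deformation of the
lattice replaces $\db$ by $\db+\epsilon\partial$ to first order, with
$\epsilon\in\mathbb C$. Keep the maximizer $\Phi\propto D\psi$ fixed in (\ref{J}). Then
$(\Phi,D^{-1}\Phi)$ also has a local maximum at $\epsilon=0$. Its first variation is a
nonzero multiple of
\[
(\delta D\,\psi,\psi)=2\Re\big(\epsilon\av{\bar v\,\partial u}\big)=\Re(\epsilon q).
\]
Hence $q=0$, in contradiction with Lemma \ref{exist}. This completes the proof of
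Theorem~\ref{main}.

\subsection{Other gauge fields and the torus of revolution}

Let $A$ be any smooth $U(1)$ field of zero total flux. In a suitable gauge its
Cauchy--Riemann operator is $e^{-f}(\db+k)e^f$, where $f$ is real and $\Delta f$ is the
field strength up to sign. The masses are twice the singular values of
$\rho^{-1/2}e^{-f}(\db+k)e^f\rho^{-1/2}$. By the min--max principle, each of them is at
least $e^{-(\max f-\min f)}$ times its value for $f=0$. So zero modes again exist exactly
for $k=0$, and for every metric
\begin{equation}\label{curved}
m_1^2\,{\rm Area}\ \ge\ 4\pi\mu(k)\,e^{-2(\max f-\min f)} .
\end{equation}
This covers the second ansatz of Ref.~\cite{DLW}, $A_\theta=A(\varphi)$ with $A$ periodic.

The metric of Ref.~\cite{DLW} is $(R_1+R_2\cos\varphi)^2d\theta^2+R_2^2d\varphi^2$ with
$R_1>R_2$. It has area $4\pi^2R_1R_2$. It is conformal to the rectangular torus with sides
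$2\pi$ and $2\pi r$, where $r=R_2/\sqrt{R_1^2-R_2^2}$. Take periodic spinors and the first
ansatz of that paper, $A_\theta=A_\theta(\theta)$ and $A_\varphi=A_\varphi(\varphi)$. Let
$\alpha$ and $\beta$ be the distances of $\frac1{2\pi}\oint A_\theta\,d\theta$ and
$\frac1{2\pi}\oint A_\varphi\,d\varphi$ from the integers.

Zero modes exist only for $\alpha=\beta=0$. Conformal covariance gives them the profile
$(R_1+R_2\cos\varphi)^{-1/2}$, the reciprocal of the one printed in Ref.~\cite{DLW}. By
part (II), the separation assumed there satisfies
\begin{equation}
m_1^2\ \ge\ \frac{\min(1/\pi,\ r,\ 1/r)}{R_1R_2}.
\end{equation}
If instead $0<\alpha^2+\beta^2/r^2\le\frac14\min(1,r^{-2})$, there is no massless fermion,
and (\ref{disc}) gives
\begin{equation}
m_1^2\ \ge\ \frac{r\alpha^2+\beta^2/r}{R_1R_2}.
\end{equation}
Both bounds persist under all conformal deformations that keep the area fixed, and they
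are optimal in that class of metrics.

\section{Conclusion}

We have determined how small the first nonzero fermion mass on $T^2$ can be at fixed area,
for every conformal class and every flat $U(1)$ background. Above the zero modes, the
optimal bound is the flat value for $y\ge\pi$ and the spherical value for $y\le\pi$, as
conjectured in Ref.~\cite{KMP}. Without zero modes, it is given by the arrival time of a
Hele-Shaw flow on the torus of Wilson lines. In particular, the B\"ar--Hijazi--Lott
invariant is now determined for all spin structures on all two-dimensional tori. For gauge
fields with curvature we have the bound (\ref{curved}), which we do not claim to be
optimal. Backgrounds of nonzero total flux have not been considered.

\end{document}
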